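\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\eps{\varepsilon}
\newcommand{\actson}{\curvearrowright}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\inter}{\operatorname{int}}

\begin{document}
\title[A Tarski alternative for amenable actions]{A Tarski alternative for amenable actions on locally compact spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a minimal amenable action of a countable group on a locally compact Hausdorff space either preserves a non-zero Radon measure or is purely infinite. There is no assumption of compactness, finite dimension or freeness. Consequently, the crossed product of a topologically free minimal amenable action on a second countable locally compact space is either stably finite or a Kirchberg algebra.
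\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Purely infinite actions on non-compact spaces were studied by Kellerhals, Monod and R{\o}rdam \cite{KMR}, following work of R{\o}rdam and Sierakowski \cite{RS} on the Cantor set. By \cite{KMR} and a theorem of Elek \cite{E}, a countable group has a free minimal amenable purely infinite action on the non-compact Cantor set exactly when it is not supramenable. In these constructions the paradoxical decompositions are built into the action. The question behind them is whether this is necessary. An invariant measure is an obstruction to paradoxicality, and for abstract sets Tarski's theorem says that it is the only one. Does the same hold for minimal amenable actions?

We first fix the definitions. Let a countable group $\Gamma$ act on a locally compact Hausdorff space $X$. A {\bf family} is a formal finite sum $A=A_1+\dots+A_r$ of subsets of $X$. For another family $B=B_1+\dots+B_s$ we write $A\prec B$ if the following holds for all compact sets $K_i\subset A_i$: each $K_i$ is a finite union of compact pieces, and each piece can be moved by an element of $\Gamma$ into one of the sets $B_j$, so that the pieces sent to the same $B_j$ have disjoint images. This is the subequivalence relation of \cite{Kerr,Ma}. The action is {\bf purely infinite} if $2U\prec U$ for every open set $U$. For totally disconnected spaces this is the notion used in \cite{KMR,E}. Our main result is the following.

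\begin{theorem}\label{main}
Let $\Gamma\actson X$ be a minimal amenable action of a countable group on a locally compact Hausdorff space. Then exactly one of the following holds.
\begin{enumerate}[(i)]
\item There is a non-zero invariant Radon measure on $X$.
\item The action is purely infinite, and $A\prec U$ for every compact set $A$ and every non-empty open set $U$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cstar}
If in addition $X$ is second countable and the action is topologically free, then $C_0(X)\rtimes_r\Gamma$ is stably finite in case (i), and is a Kirchberg algebra in the UCT class in case (ii).
\end{corollary}

For totally disconnected $X$, Theorem \ref{main} follows from the recent theorem of Liu, Ma and Wu \cite{LMW} on ample groupoids, and for free actions also from that of Elek and Tim\'ar \cite{ET}. Both build on the clopen matchings of Glasner and Liu \cite{GL}. For compact $X$ of arbitrary dimension the theorem was proved by Gardella, Geffen, Kranz and Naryshkin \cite{GGKN} when $\Gamma$ has paradoxical towers. The compact case of Theorem \ref{main} contains their Conjecture D, and with it Problem XXXII(2) and the part of Problem XXXIII in \cite{STW} that concerns non-amenable groups. On non-compact spaces the group does not decide which alternative occurs: amenable groups have purely infinite actions, and non-amenable groups have amenable actions preserving a Radon measure.

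Neither amenability nor the acting group can be dispensed with. Boldrini and Prasad \cite{BP} constructed non-amenable minimal actions that satisfy neither (i) nor (ii). Keuppens and Mart\'inez realized R{\o}rdam's simple $C^*$-algebra with a finite and an infinite projection \cite{R} by a minimal amenable \'etale groupoid (see the introduction of \cite{LMW}). So the theorem and its corollary fail for \'etale groupoids.

Here is an outline of the proof. In a factor of $X$ generated by finitely many functions, an open cover can be made disjoint at the cost of one copy of the supports of these functions (Section \ref{thin}). This replaces finite dimensionality. In Sections \ref{stab} and \ref{small} we find, for every $U$, such a factor which has no invariant measure and whose generating functions have total support $\prec 9U$. This is the part of the proof that needs a group. We use Furstenberg boundaries at points with non-amenable stabilizer, and a spanning forest elsewhere. In this factor, arbitrarily many copies of $A$ fit into a fixed number $m$ of copies of the supports. In Sections \ref{tokens} and \ref{reduce} we halve $m$, after setting aside a part of $A$ that amenability allows us to move into a very small target. These small targets add up to a bounded multiple of $U$. Iterating, we get $A\prec CU$ with an absolute constant $C$, and minimality removes the constant.

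\section{Families of sets}\label{families}
The relation $\prec$ is transitive and additive, and it passes to preimages under continuous equivariant maps. A set covered by finitely many open sets $O_l$ satisfies $A\prec\sum O_l$. If $A\prec B$, where $A$ is compact and $B$ is open, then the pieces can be thickened to open sets, so some open neighbourhood of $A$ is still $\prec B$.

A family can be regarded as a single subset of $X\times\Z$, on which $\Gamma\times\Z$ acts. This does not change the relation $\prec$, and it preserves all the hypotheses on actions that we use. So statements proved for sets also hold for families.

An open set $U$ is {\bf full} if $\Gamma U=X$. The action is {\bf cocompact} if there is a relatively compact full open set. In that case every full open set contains the support of some $f\in C_c(X)$ with $\{f\neq0\}$ full. We write $[n]=\{1,\dots,n\}$.

\begin{lemma}\label{count}
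Let $D_1,\dots,D_r$ be open sets and let $E_i$ be the set of points lying in at least $i$ of them. Then
$$\sum_{i\geq1}E_{2i}\ \prec\ \sum_l D_l\ \prec\ 2\sum_{i\geq1}E_i\,.$$
\end{lemma}
\begin{proof}
For functions $w_l\in C_c(D_l,[0,1])$ put $s_l=w_1+\dots+w_l$. Given compact sets $K_i\subset E_{2i}$, choose the $w_l$ so that $s_r\geq 2i$ on $K_i$. The pieces
$K_i\cap\supp w_l\cap\{s_{l-1}\leq 2i\leq s_l\}\subset D_l$
cover $K_i$, and they are disjoint for fixed $l$. This proves the first relation.

Given compact sets $K_l\subset D_l$, choose $w_l=1$ on $K_l$. The pieces
$K_l\cap\{s_{l-1}+\frac14\leq\frac i2\leq s_l-\frac14\}\subset E_{\lceil i/2\rceil}$, $i\geq 1$,
cover $K_l$, and they are disjoint for fixed $i$. This proves the second one.
\end{proof}

The next lemma is the usual consequence of Tarski's argument.

\begin{lemma}\label{tarski}
Suppose that the action is cocompact and has no non-zero invariant Radon measure. Let $V$ be an open family with full union. Then there is $m$ such that $A\prec mV$ for every compact family $A$.
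\end{lemma}
\begin{proof}
Preorder the free abelian group on the non-empty compact sets by declaring $B-A$ positive when $A\prec B$. A compact set $C$ with full interior is an order unit. A state on this group would be a non-zero invariant content, and so would give a non-zero invariant Radon measure \cite[\S53]{Hal}. Hence there is no state, and therefore $-kC$ is positive for some $k\geq1$ \cite[Chapter 4]{Good}. Thus $B+C\prec B$ for some compact family $B$. Then $NC\prec B$ for all $N$, so $A\prec B$ for every compact family $A$. Finally, $B\prec mV$ for some $m$.
\end{proof}

Recall \cite{AD} that the action is {\bf amenable} if for every compact $Q\subset X$, finite $\Delta\subset\Gamma$ and $\eps>0$ there are a finite set $S\subset\Gamma$ and a continuous map $\mu:X\to\Prob(S)$ such that
$$\|\mu_{\gamma x}-\gamma\mu_x\|_1<\eps\qquad(x\in Q,\ \gamma\in\Delta)\,.$$
Amenability lets us average solutions of finite matching problems. The idea of cutting such an average at a threshold comes from \cite{GGKN}.

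Let $A=\sum A_p$ be a compact family and $W=\sum W_e$ an open one. Suppose that we are given pairwise disjoint finite non-empty sets $L_p$ of {\bf options}, and that each $\delta\in L_p$ comes with an element $\gamma_\delta\in\Gamma$ and an index $e_\delta$ such that $\gamma_\delta A_p\subset W_{e_\delta}$. Let $S\subset\Gamma$ be finite. A {\bf client at $x\in X$} is a pair $(s,p)$ with $s\in S$ and $sx\in A_p$. Its option $\delta\in L_p$ {\bf occupies} the pair $(\gamma_\delta s,e_\delta)$. We call these data {\bf $S$-solvable} if for every $x$ one can select at least half of the options of each client at $x$ so that no pair is occupied twice.

\begin{lemma}\label{average}
Suppose that the action is amenable. For every compact $Q\subset X$ and finite $\Delta\subset\Gamma$ there is a finite $S\subset\Gamma$ with the following property. If the data above are $S$-solvable, all $A_p$ lie in $Q$ and all $\gamma_\delta$ lie in $\Delta$, then $A\prec4W$.
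\end{lemma}
\begin{proof}
Take $S$ and $\mu$ for $\eps=\frac16$. The sets $A_p$ are closed, so a selection that works at $x$ works at all nearby points. Using a partition of unity on $S^{-1}Q$ we obtain continuous functions $x\mapsto c(x,s,\delta)\in[0,1]$, zero for $s\notin S$, such that
\begin{itemize}
\item $\sum_{\delta:\,e_\delta=e}c(x,\gamma_\delta^{-1}t,\delta)\leq1$ for all $x\in X$, $t\in\Gamma$ and $e$;
\item for each client $(s,p)$ at $x$, the mean of $c(x,s,\delta)$ over $\delta\in L_p$ is at least $\frac12$.
\end{itemize}
Put $F_\delta(y)=\sum_t\mu_y(t)\,c(t^{-1}y,\gamma_\delta^{-1}t,\delta)$. Then $\sum_{e_\delta=e}F_\delta\leq1$. For $a\in A_p$ and $\delta\in L_p$ we have
$$F_\delta(\gamma_\delta a)>\sum_s\mu_a(s)\,c(s^{-1}a,s,\delta)-\tfrac16\,,$$
so $F_\delta(\gamma_\delta a)>\frac13$ for some $\delta\in L_p$. Hence $A\prec\sum D_\delta$, where $D_\delta=W_{e_\delta}\cap\{F_\delta>\frac13\}$. For fixed $e$, no point lies in three of the sets $D_\delta$ with $e_\delta=e$. So $\sum D_\delta\prec4W$ by Lemma \ref{count}.
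\end{proof}

\section{Factors with thin boundaries}\label{thin}
Let $u_1,\dots,u_r\in C_c(X,\R)$ and suppose that $\bigcup\{u_i\neq0\}$ is full. The map
$$\pi:X\to\R^{[r]\times\Gamma},\qquad \pi(x)=(u_i(\gamma x))_{i,\gamma}$$
never vanishes, and it extends by $0$ to the one-point compactification of $X$. So $Z=\pi(X)$ is a locally compact metrizable cocompact $\Gamma$-space, and $\pi:X\to Z$ is proper. We call $Z$ the {\bf factor generated by} $u_1,\dots,u_r$, and
$$V=\sum_i\{z\in Z\mid u_i(z)\neq0\}$$
its {\bf support family}. We identify subsets of $Z$ and functions on $Z$ with their pullbacks to $X$. For families in $Z$, the symbol $\prec$ refers to $Z$, and $\prec_X$ denotes the weaker relation between their preimages in $X$.

The following lemma plays the role that general position plays in finite dimension, for instance in the thin boundary property of Geffen, Hua and Kranz \cite{GHK}.

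\begin{lemma}\label{boundary}
Let $O_1,\dots,O_l\subset Z$ be open.
\begin{enumerate}[(a)]
\item If $C_j\subset O_j$ are compact, then there are compact sets $P_j\subset O_j$ with $C_j\subset\inter P_j$ and $\sum\partial P_j\prec V$.
\item If the $O_j$ cover a compact set $A$, then there are open sets $G_j,T_j\subset O_j$, together covering $A$, such that the $G_j$ are pairwise disjoint and $\sum T_j\prec V$.
\end{enumerate}
\end{lemma}
\begin{proof}
A box is a set defined by finitely many conditions $a\leq u_i(\gamma z)\leq b$. Cover each $C_j$ by the interiors of finitely many compact boxes inside $O_j$. Enlarge the boxes slightly, so that all the numbers $a,b$ occurring in all of them are non-zero and distinct. Let $P_j$ be the union of the boxes for $C_j$. Then $\partial P_j$ is covered by the corresponding compact sets $\{u_i\circ\gamma=t\}$. The element $\gamma$ moves such a set onto $\{u_i=t\}\subset\{u_i\neq0\}$, and for fixed $i$ these images are disjoint. This proves (a).

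For (b), apply (a) to compact sets $C_j\subset O_j$ covering $A$. Put $G_j=\inter P_j\setminus\bigcup_{i<j}P_i$ and let $T_j$ be a small neighbourhood of $\partial P_j$.
\end{proof}

We also need to divide $V$ approximately.

\begin{lemma}\label{cells}
Suppose that a member $V_*$ of the family $V$ is full. Let $N_j$ be at most $J$ positive integers with $\sum1/N_j\leq1$. Then there are open families $W_j$ in $Z$ such that
$$V\prec4N_jW_j,\qquad W_j\prec3V,\qquad\sum_jW_j\prec JV_*+2V\,.$$
\end{lemma}
\begin{proof}
Regard $V$ as a single set. Cover its closure by finitely many translates $\gamma_l^{-1}V_*$ and apply Lemma \ref{boundary}(b). The open subsets $\gamma_l(V\cap G_l)$ and $\gamma_lT_l$ of $V_*$ form a family $D$ with $V\prec D\prec2V$. Define $E_i$ for this family as in Lemma \ref{count}, and put $E_0=V_*$ and
$$W_j=\sum_{i\geq0}E_{2N_ji}\,.$$
The sets $E_i$ decrease, so $V\prec2\sum_{i\geq1}E_i\prec4N_jW_j$. At most $x$ pairs $(j,i)$ with $i\geq1$ satisfy $N_ji\leq x$. Therefore
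$$\sum_j\sum_{i\geq1}E_{2N_ji}\prec\sum_{i\geq1}E_{2i}\prec D\prec2V\,,$$
which gives the other two relations.
\end{proof}

\section{Non-amenable stabilizers}\label{stab}
In this section the action on $X$ is amenable. Fix $f\in C_c(X,[0,1])$ such that $U=\{f>0\}$ is full, and let $Z_0$ be the factor generated by $f$. Fix a compact set $Q\subset U$ in $Z_0$ and a finite set $B\subset\Gamma$. For $z\in Z_0$ put
$$\Sigma(z)=\{b\in B\mid bz=z\}\,.$$
We call $z$ {\bf wild} if $\Sigma(z)$ generates a non-amenable group. Although $X$ has amenable stabilizers, $Z_0$ may have wild points. We show that one more function makes them negligible, however large $B$ is.

\begin{proposition}\label{wild}
For every $\eps>0$ there are $\beta\in C_c(X)$ supported in $U$ and a non-negative $\xi\in C_c(Z_0)$ such that
\begin{itemize}
\item $\xi\geq1$ on a neighbourhood of the set of wild points of $Q$;
\item $\int\xi\,d\lambda\leq\eps\lambda(U)$ for every invariant Radon measure $\lambda$ on any factor whose generators include $f$ and $\beta$.
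\end{itemize}
\end{proposition}

List the subsets of $B$ that generate non-amenable groups as $\Sigma_1,\dots,\Sigma_r$, so that $\Sigma_i\supsetneq\Sigma_j$ implies $i<j$. Let $H_i=\langle\Sigma_i\rangle$. For a finitely supported signed measure $m$ on $\Gamma$ write $m\beta=\sum_hm(h)\,\beta\circ h$.

\begin{lemma}\label{islands}
For every $\eta>0$ there are $\beta_i\in C(X,[0,1])$ and finitely supported $m_i,m_i'\in\Prob(H_i)$ such that on $Q$ we have
\begin{enumerate}[(a)]
\item $m_j\beta_j>1-\eta$;
\item $m_j\beta_i<\eta$ if $\Sigma_j\subsetneq\Sigma_i$;
\item $m_j'\beta_i<\eta$ if $\Sigma_j\subseteq\Sigma_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y_i$ be the Furstenberg boundary of $H_i$. It is a compact $H_i$-space in which the orbit closure of every probability measure contains all the Dirac measures \cite{Gl}. Its point stabilizers are amenable \cite[Proposition 2.7]{BKKO}. Fix $y_i\in Y_i$.

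We choose finite sets $T_j\subset H_j$ recursively and put $E_j=T_jy_j\subset Y_j$. We require, for every $i$ with $\Sigma_i\supsetneq\Sigma_j$, that $|E_i|<\eta|T_j|$ and that for each $e\in E_i$ the points $t^{-1}e$, $t\in T_j$, are distinct. This is possible: the stabilizers in $H_j$ of the finitely many points $e$ are amenable, so they have infinite index, and finitely many of their cosets cannot cover $H_j$ \cite{Neu}. In the same way choose $T_j'\subset H_j$ satisfying these requirements for all $i$ with $\Sigma_i\supseteq\Sigma_j$.

Let $\varphi_i\in C(Y_i,[0,1])$ equal $1$ on $E_i$ and vanish outside a small neighbourhood of $E_i$. If the neighbourhood is small enough, then at each point of $Y_i$ at most $|E_i|$ of the functions $\varphi_i\circ t$, $t\in T_j$, are non-zero, whenever $\Sigma_j\subsetneq\Sigma_i$. So their mean is less than $\eta$. The same holds for $T_j'$ when $\Sigma_j\subseteq\Sigma_i$.

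Let $\bar\varphi_j$ be the mean of $\varphi_j\circ t$ over $t\in T_j$, so that $\bar\varphi_j(y_j)=1$. There is a finitely supported $m\in\Prob(H_j)$ with $m\bar\varphi_j>1-\eta$ on $Y_j$. Otherwise the Hahn--Banach theorem would give a probability measure $\nu$ on $Y_j$ with $\int\bar\varphi_j\circ h\,d\nu\leq1-\eta$ for all $h\in H_j$, and the orbit closure of $\nu$ would miss $\delta_{y_j}$. Let $m_j$ be the law of $th$, where $t$ is uniform in $T_j$ and $h$ is independent with law $m$. Let $m_j'$ be uniform on $T_j'$. Then (a), (b) and (c) hold for the functions $\varphi_i$, everywhere on the boundaries.

Choose maps $\theta_i:\Gamma\to Y_i$ that are equivariant for left multiplication by $H_i$, and put
$$\beta_i(x)=\sum_\gamma\mu_x(\gamma)\,\varphi_i(\theta_i(\gamma))\,.$$
If $\mu$ is sufficiently close to being equivariant on $Q$, these functions inherit the strict inequalities.
\end{proof}

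\begin{proof}[Proof of Proposition \ref{wild}]
Apply Lemma \ref{islands} with $\eta=10^{-r-1}$. We shall put
$$\beta=\sum_{i=1}^r10^{-i}\chi_i\beta_i,\qquad\xi=\sum_{i=1}^r\xi_i\,,$$
where $\chi_i,\xi_i\in C_c(Z_0,[0,1])$ are chosen recursively. Let $\Omega_i$ be the interior of $\{\xi_i=1\}$. Suppose that the functions with $i<j$ have been chosen, and that $\Omega_1\cup\dots\cup\Omega_{j-1}$ contains every $z\in Q$ with $\Sigma(z)\in\{\Sigma_1,\dots,\Sigma_{j-1}\}$. The set
$$Q_j=\{z\in Q\mid\Sigma(z)\supseteq\Sigma_j\}\setminus(\Omega_1\cup\dots\cup\Omega_{j-1})$$
is compact, and $\Sigma(z)=\Sigma_j$ on it. Choose $\chi_j$ equal to $1$ on $Q_j$ and supported in the open set $\{z\in U\mid\Sigma(z)\subseteq\Sigma_j\}$.

Let $x\in X$ lie over $z\in Q_j$. Each $\chi_i$ is constant on $H_jx$. If $i<j$ and $\chi_i(z)\neq0$, then $\Sigma_j\subsetneq\Sigma_i$. So by Lemma \ref{islands},
$$(m_j-m_j')\Big(\sum_{i\leq j}10^{-i}\chi_i\beta_i\Big)(x)\geq10^{-j}(1-2\eta)-\eta>\tfrac12\,10^{-j}\,.$$
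The factor map is proper, so the strict inequality holds over a relatively compact open neighbourhood $O_0$ of $Q_j$ in $Z_0$. The terms with $i>j$ will contribute at most $10^{-j}/9$. Hence, whatever the later choices are,
\begin{equation}\label{gain}
(m_j-m_j')\beta>\tfrac13\,10^{-j}\quad\text{over }O_0\,.
\end{equation}

Let $F\subset H_j$ be a finite symmetric set containing $1$ and the supports of $m_j$ and $m_j'$. Since $Q_j$ is $H_j$-invariant, for any $n$ there are open sets $O_0\supset O_1\supset\dots\supset O_n\supset Q_j$ with $F\overline{O_{l+1}}\subset O_l$. For $0\leq l<n$ take a continuous function with values in $[0,1]$ that is $1$ on $O_{l+1}$ and is supported in $O_l$. Let $\xi_j$ be the mean of these $n$ functions. Then $Q_j\subset\Omega_j$, and $|\xi_j\circ h-\xi_j|\leq2/n$ for $h\in F$. This completes the recursion.

By \eqref{gain} and the invariance of $\lambda$,
$$\tfrac13\,10^{-j}\int\xi_j\,d\lambda\leq\int\sum_h(m_j-m_j')(h)\,(\xi_j\circ h^{-1}-\xi_j)\,\beta\,d\lambda\leq\frac4n\,\lambda(U)\,.$$
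So it suffices to take $n\geq12r10^r/\eps$ at every step.
\end{proof}

\section{A small factor without invariant measures}\label{small}
\begin{proposition}\label{factor}
Suppose that $\Gamma\actson X$ is amenable and cocompact and has no non-zero invariant Radon measure. For every full open set $U$ there is a factor, generated by finitely many functions, which has no non-zero invariant Radon measure and whose support family satisfies $V\prec_X9U$.
\end{proposition}

The absence of invariant measures is witnessed by a flow with positive divergence, but this flow may use many edges at each point. We reroute it onto a forest, in the manner of minimal spanning forests \cite{LPS}.

\begin{proof}
Shrinking $U$, we may assume that $U=\{f>0\}$, with $f$ and $Z_0$ as in Section \ref{stab}. The support family of $Z_0$ is $U$. For small $t>0$ the function $f_0=\max(f-t,0)$ is non-zero on a full set. So there is $c>0$ such that $\lambda(U)\leq c\int f_0\,d\lambda$ for every invariant Radon measure $\lambda$ on any factor whose generators include $f$. We write $\partial_gw=w-w\circ g^{-1}$.

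\medskip\noindent{\bf Step 1: a flow.}
Consider the quotient of $C_c(U,\R)$, with $U$ regarded as a subset of $X$, by the span of the functions $\partial_gw$, $w\in C_c(U\cap g^{-1}U)$. The image of $f_0$ is an order unit. A state on this quotient would be a non-zero Radon measure on $U$ invariant under partial translations, and it would extend to an invariant Radon measure on $X$. So there is no state. By the Hahn--Banach theorem there are a finite set $E\subset\Gamma\setminus\{1\}$ and $w_g\in C_c(U\cap g^{-1}U)$ with
$$\sum_{g\in E}\partial_gw_g\geq f_0\,.$$
Choose a compact $Q\subset U$ in $Z_0$ containing $\supp w_g$ and $g\supp w_g$ for all $g\in E$. Put $\Delta=E\cup\{1\}$, take $S$ from Lemma \ref{average} for $\supp f$ and $\Delta$, and let $B=(\Delta S)(\Delta S)^{-1}$.

\medskip\noindent{\bf Step 2: removing the wild points.}
Take $\beta$ and $\xi$ from Proposition \ref{wild}. Let $\Omega$ be the interior of $\{\xi\geq1\}$ and $\kappa=\max(1-\xi,0)$. Replace $w_g$ by $\kappa\cdot(\kappa\circ g)\cdot w_g$. This changes $\partial_gw_g$ by at most $\|w_g\|_\infty(2\xi+\xi\circ g+\xi\circ g^{-1})$. So, if $\eps$ is small enough, the new functions satisfy
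\begin{equation}\label{flow}
\sum_{g\in E}\partial_gw_g\geq f_0-\zeta,\qquad\int\zeta\,d\lambda\leq\frac12\int f_0\,d\lambda\,,
\end{equation}
where $\zeta\in C_c(Z_0)$ and $\lambda$ is any measure as in Proposition \ref{wild}. Now $\supp w_g$ and $g\supp w_g$ lie in $Q\setminus\Omega$.

Every $z\in Q\setminus\Omega$ has a neighbourhood $O\subset U$ with $bO\cap O=\emptyset$ for $b\in B\setminus\Sigma(z)$, and $\Sigma(z)$ generates an amenable group. By Lemma \ref{boundary}(b) we can therefore cover $Q\setminus\Omega$ by finitely many open sets $U_\alpha\subset U$ of $Z_0$ such that $\sum U_\alpha\prec2U$ and each group
$$\Lambda_\alpha=\langle\, b\in B\mid bU_\alpha\cap U_\alpha\neq\emptyset\,\rangle$$
is amenable.

A {\bf type} is a triple $\tau=(\alpha,g,\alpha')$ with $g\in E$. We write $g_\tau=g$ and $\partial_\tau=\partial_g$. By a partition of unity, the left side of \eqref{flow} equals $\sum_\tau\partial_\tau w_\tau$, where $w_\tau\in C_c(X)$ is supported in $U_\alpha\cap g^{-1}U_{\alpha'}$. Lemma \ref{boundary}(a) gives compact sets $P_\tau\supset\supp w_\tau$ and open sets $T_\tau\supset\partial P_\tau$ in $Z_0$, both inside $U_\alpha\cap g^{-1}U_{\alpha'}$, with $\sum T_\tau\prec U$. The set $D_\tau=P_\tau\cup T_\tau$ is open.

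\medskip\noindent{\bf Step 3: a forest.}
Order the types linearly. We regard $z\in D_\tau$ as an {\bf edge} of type $\tau$ from $z$ to $g_\tau z$. It carries the element $g_\tau$, or $g_\tau^{-1}$ when traversed backwards. A {\bf jump} goes from $z$ to $bz$ and carries $b$, where $z,bz\in U_\alpha$ and $b\in\Lambda_\alpha$ for some $\alpha$. An edge $z\in D_\tau$ is {\bf redundant} if there is a walk from $z$, made of jumps and of edges of smaller types, along which the product of the carried elements is $g_\tau$. This is an open condition. Let $K_\tau$ be the compact set of non-redundant edges in $P_\tau$.

For $z\in Z_0$ consider the multigraph on $\Delta S$ that has an edge of type $\tau$ from $s$ to $g_\tau s$ whenever $s\in S$ and $sz\in K_\tau$. We claim that it is a forest. Call two vertices $s,s'$ twins if $sz$ and $s'z$ lie in a common $U_\alpha$. Suppose that there is a cycle, and take a shortest arc of it, of positive length, whose ends are twins. It may be the whole cycle.

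Two different edges of the same type have distinct twin tails and distinct twin heads. If both were on our arc, one of these two pairs would bound a shorter arc. So the edges of the arc have distinct types. The ends of the arc are joined by a jump, because $s's^{-1}\in B$. Hence the edge of the arc with the largest type is redundant, a contradiction.

There are finitely many possible cycles, and the absence of each one says that certain translates of the compact sets $K_\tau$ have empty intersection. So the claim remains true for small compact neighbourhoods $N_\tau\subset D_\tau$ of the $K_\tau$. Give $N_\tau$ the two options $1$ and $g_\tau$, both leading into $U$. In a finite forest the edges can be assigned distinct endpoints, so these data are $S$-solvable. By Lemma \ref{average},
$$\sum_\tau N_\tau\prec_X4U\,.$$

\medskip\noindent{\bf Step 4: rerouting.}
The set $D_\tau$ is covered by $\inter N_\tau$, by $T_\tau$, and by open sets on each of which a single pattern of walk witnesses redundancy. If $w\in C_c(X)$ is supported in a set of the last kind, then $\partial_\tau w$ telescopes along the walk. It becomes a sum of terms $\partial_\sigma v$, with $\sigma<\tau$ and $v$ supported in $D_\sigma$, and of terms $\partial_bv$, with $b\in\Lambda_\alpha$ and $v$ supported in $U_\alpha\cap b^{-1}U_\alpha$. Treating the types in decreasing order, with partitions of unity, we obtain
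\begin{equation}\label{reroute}
\sum_\tau\partial_\tau w_\tau=\sum_\tau\partial_\tau(w_\tau'+w_\tau'')+\sum_\alpha u_\alpha\,.
\end{equation}
Here $w_\tau'$, $w_\tau''$ and $u_\alpha$ belong to $C_c(X)$ and are supported in $N_\tau$, $T_\tau$ and $U_\alpha$, respectively. Each $u_\alpha$ is a finite sum $\sum_b\partial_bv_b$ with $b\in\Lambda_\alpha$ and $v_b\in C_c(X)$.

Let $Z$ be the factor generated by $f$, $\beta$ and all the $w_\tau'$, $w_\tau''$ and $u_\alpha$. Its support family satisfies $V\prec_XU+U+4U+U+2U=9U$.

Let $\lambda$ be an invariant Radon measure on $Z$. The functions $v_b$ need not be defined on $Z$, but there is $\rho\in C_c(Z)$ with $|v_b|\leq\rho$ for all $b$. For a finite set $F\subset\Lambda_\alpha$ we get
$$\Big|\sum_{h\in F}u_\alpha\circ h\Big|\leq\sum_b\ \sum_{h\in F\triangle b^{-1}F}\rho\circ h\,.$$
Integrating and letting $F$ run through a F{\o}lner sequence, we see that $\int u_\alpha\,d\lambda=0$. So the right side of \eqref{reroute} has integral zero. By \eqref{flow} we get $\int f_0\,d\lambda=0$, and hence $\lambda=0$.
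\end{proof}

\section{Token systems}\label{tokens}
Let $Z$ be a factor with support family $V$. Fix an open set $W\subset Z$, a finite set $\Delta\subset\Gamma$ and positive integers $n$ and $\ell$. The elements of $\Delta\times[n]$ are called labels.

\begin{definition}
A {\bf token system} of size $K$ on a compact set $A\subset Z$ consists of a relatively compact open set $O\supset A$ and a locally constant map $L$ which assigns a set $L(a)$ of $K$ labels to each $a\in O$. If $(\gamma,i)\in L(a)$, then $(a,\gamma,i)$ is a {\bf token} with {\bf owner} $a$, {\bf target} $\gamma a$ and {\bf slot} $i$. We require that all targets lie in $W$, and that no two tokens have both the same target and the same slot. A subsystem is obtained by shrinking $O$ and the sets $L(a)$.
\end{definition}

Suppose that some of the tokens are grouped into vertices, each vertex consisting of tokens with a single owner. For $i\neq j$, the {\bf $(i,j)$-graph} on these vertices has an edge for each pair of tokens with slots $i$ and $j$ and a common target. Loops and multiple edges are allowed. Traversed from $(a,\gamma,i)$ to $(a',\gamma',j)$, the edge carries $\gamma'^{-1}\gamma$, and in the other direction it carries the inverse. A {\bf short cycle} is a non-backtracking closed walk, of length between $1$ and $\ell$, along which the product of the carried elements is $1$.

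The next lemma thins out a token system so that, at each target, each colour class of slots either loses a token or becomes tree-like. It is modelled on sinkless orientations in distributed computing \cite{GS}, where a vertex is served by a short cycle or by a path to a vertex that needs nothing.

\begin{lemma}\label{round}
For every $K'$ there is $K$, depending only on $K'$ and $n$, with the following property. Let $(O,L)$ be a token system of size $K$ on $A$, and let $h$ be a colouring of $[n]$. Then there are an open set $T\prec V$, a subsystem $(O',L')$ of size $K'$ on $A\setminus T$, and a partition of $O'$ into two open sets, whose points are called {\bf rigid} and {\bf loose}, such that:
\begin{enumerate}[(a)]
\item If $h(i)=h(j)$, then the $(i,j)$-graph of $L'$ on the rigid owners has no short cycle.
\item If a loose owner has an $L'$-token with target $y$ and slot $i$, then some $L$-token with target $y$ and a slot of colour $h(i)$ is not an $L'$-token.
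\end{enumerate}
\end{lemma}
\begin{proof}
Put $K_0=(K')^{2^{n^2}}$ and $K=K'K_0$. Split the tokens of each owner $a$ into $K'$ {\bf blocks} of size $K_0$, by a rule depending only on $L(a)$. The blocks form the space $O\times[K']$. Two different tokens are {\bf rivals} if they have the same target and their slots have the same colour. Two blocks are rivals if they contain rival tokens.

\medskip\noindent{\bf Step 1: a height function.}
Choose continuous functions $0\leq\sigma\leq\omega\leq1$ on $Z$ with $\{\omega>0\}=O$ and $\{\sigma>0\}=O\setminus A$, and evaluate them on blocks through the owner. Consider the equation
\begin{equation}\label{height}
\psi(v)=\max\Big(\sigma(v),\ \tfrac14\,\omega(v)\max_{v'\text{ rival of }v}\psi(v')\Big)\,,
\end{equation}
where an empty maximum is $0$. If $\psi$ is continuous and $0\leq\psi\leq\omega$, then the right side has the same properties. Indeed, $L$ is locally constant, so a rival can disappear only when its owner tends to the boundary of $O$, where $\omega$ vanishes. The right side is a contraction in $\psi$, so \eqref{height} has a continuous solution.

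If the owner of $v$ is in $A$ and $\psi(v)>0$, then $v$ has a rival $v'$ with $\psi(v')\geq4\psi(v)$. The set $C=\{\psi=0\}$ lies over $A$, so it is compact. By \eqref{height} it contains all the rivals of its members.

\medskip\noindent{\bf Step 2: marking tokens near $C$.}
We mark $K'$ tokens in each block of $C$, in a locally constant way, so that for $h(i)=h(j)$ the $(i,j)$-graph of marked tokens, with the blocks as vertices, has no short cycle. Initially all tokens are marked. We treat the pairs $\{i,j\}$ one at a time, each time passing from $M^2$ to $M$ marked tokens per block, and we discard any excess at the end.

Split the $M^2$ marked tokens of each block into $M$ {\bf bundles} of size $M$, by a rule depending only on their labels. Consider the $(i,j)$-graph on the bundles. The existence of an edge with two prescribed labels is a clopen condition on $C$. It is closed because $C$ is compact. It is open because rivals persist under small perturbations and stay in $C$.

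Let $\mathbb F$ be the free group on the pairs of labels with slots $i$ and $j$. Each edge, traversed from slot $i$ to slot $j$, spells a generator of $\mathbb F$, and it spells the inverse in the other direction. A short cycle spells a non-trivial reduced word $w=s_r\cdots s_1$, where $s_1$ is its first letter. Fix a left-invariant order on $\mathbb F$. After reversing the cycle if necessary, $w>1$. Order $\mathbb F\times\Z$ lexicographically and let $\mathbb F$ act on its first coordinate from the left.

For a bundle $u$ lying on a short cycle, let $\Phi(u)$ be the minimum of
$$(s_l\cdots s_1,\,-l)\in\mathbb F\times\Z$$
over all short cycles with $w>1$ and all $0\leq l<r$ such that the cycle is at $u$ after $l$ steps. Take the next edge of a minimizing cycle, breaking ties by a fixed order of the words. Say it spells $s$ and leads to $u'$. Then
\begin{equation}\label{descent}
\Phi(u')<s\,\Phi(u)\,.
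\end{equation}
Indeed, $\Phi(u')\leq(s_{l+1}\cdots s_1,-l-1)$ if $l+1<r$, and $\Phi(u')\leq(1,0)<(w,-l)$ if $l+1=r$. Call the token through which this edge leaves $u$ the {\bf winner} of $u$. Inequality \eqref{descent} cannot hold for both directions of an edge. So the token at the other end is not a winner, although its bundle lies on a short cycle.

If a block has a bundle that lies on no short cycle, keep the marks of the first such bundle. Otherwise keep the marks of its $M$ winners. A marked winner is now on no marked $(i,j)$-edge. Therefore a marked short cycle of blocks would be a short cycle of bundles that lie on no short cycle, which is impossible. All choices are locally constant on $C$.

After all the pairs have been treated, extend the marking to a locally constant one on an open neighbourhood $\Omega$ of $C$. If $\Omega$ is small enough, there are still no marked short cycles in it. Otherwise, since there are finitely many sequences of labels, a limit of such cycles would be a marked short cycle in $C$.

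\medskip\noindent{\bf Step 3: the subsystem.}
Choose $\eps>0$ such that every block over $A$ with $\psi\leq\eps$ lies in $\Omega$. We allow an owner $a\in O$ to make the following choices.
\begin{itemize}
\item A rigid choice consists of the marked tokens of one block $v\in\Omega$ of $a$ with $\psi(v)<2\eps$.
\item A loose choice requires $\psi>\eps$ on all blocks of $a$. It consists of one token from each block $v$, and this token must have a rival in a block $v'$ with $\psi(v')>2\psi(v)$.
\end{itemize}
Each of the finitely many possible choices is allowed on an open set. By Step 1 and the choice of $\eps$, these sets cover $A$. Apply Lemma \ref{boundary}(b) to this cover. Let $T$ be the union of the sets $T_j$ and $O'$ the union of the sets $G_j$. On each $G_j$ make the corresponding choice.

Property (a) follows from Step 2, since a rigid owner uses a single block. For (b), consider the $L$-tokens with target $y$ and a slot of colour $h(i)$, and take one whose block maximizes $\psi$. By the definition of a loose choice the maximum exceeds $2\eps$, so this token belongs to no rigid choice. By maximality it belongs to no loose choice.
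\end{proof}

\section{Reducing the multiplicity}\label{reduce}
Each application of Lemma \ref{round} costs one copy of $V$. But a target can lose only $n$ tokens in total, and one application treats many colour classes at once. So far fewer than $n$ applications make almost all pairs of slots tree-like. We need suitable colourings.

\begin{lemma}\label{design}
Let $k=q^2$ and $R>16k\log n$. There are colourings $h_1,\dots,h_R:[n]\to[q]$ with the following property. For any $k$ disjoint two-element subsets of $[n]$, there are more than $Rq/4$ pairs $(t,c)$ such that $h_t^{-1}(c)$ contains one of these subsets.
\end{lemma}
\begin{proof}
Choose all the values independently and uniformly. Fix the $k$ subsets, and let $Y_t\in[0,1]$ be the proportion of colours $c$ for which $h_t^{-1}(c)$ contains one of them. The $Y_t$ are independent, with mean $1-(1-q^{-2})^k>\frac12$. By Hoeffding's inequality, $\sum Y_t\leq R/4$ with probability at most $e^{-R/8}$. There are at most $n^{2k}<e^{R/8}$ choices of the subsets.
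\end{proof}

\begin{proposition}\label{phase}
Let $n,q,R$ be positive integers and $k=q^2$. Suppose that $R>16k\log n$ and $Rq>4n$. There is $K$, depending only on these numbers, with the following property. Let $Z$ be a factor of an amenable action on $X$, with support family $V$. Let $A$ be compact and $W$ open in $Z$, and suppose that $KA\prec nW$. Then $A$ is covered by open sets $T$ and $D$ with
$$T\prec(R+1+2k)V+2kW,\qquad D\prec_X4W\,.$$
\end{proposition}
\begin{proof}
Put $K_R=2Rn^2$. Let $K_{t-1}$ be the number given by Lemma \ref{round} for $K'=K_t$, and let $K=K_0$.

Thicken the pieces that witness $KA\prec nW$ to relatively compact open sets. Give each piece the label $(\gamma,i)$ if it is moved by $\gamma$ into the $i$-th copy of $W$, and let $\Delta$ be the set of the elements $\gamma$ that occur. Every point of $A$ lies in $K$ pieces with distinct labels. So Lemma \ref{boundary}(b) gives an open set $T_0\prec V$ and a token system of size $K_0$ on $A_0=A\setminus T_0$. Take $S$ from Lemma \ref{average} for $A$ and $\Delta$, and put $\ell=|S|$.

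Apply Lemma \ref{round} successively with the colourings $h_1,\dots,h_R$ of Lemma \ref{design}. In round $t$ we get an open set $T_t\prec V$ and a token system $(O_t,L_t)$ of size $K_t$ on $A_t=A_{t-1}\setminus T_t$.

Consider two $L_R$-tokens with owners in $A_R$, a common target $y$ and slots $i\neq j$. We call them {\bf separated} if there is $t$ such that $h_t(i)=h_t(j)$ and both owners were rigid in round $t$. Otherwise we say that $\{i,j\}$ is {\bf bad at $y$}.

There cannot be $k$ disjoint bad pairs at $y$. Indeed, suppose that $h_t^{-1}(c)$ contains a bad pair. One of its two owners was loose in round $t$. By Lemma \ref{round}(b), a slot in $h_t^{-1}(c)$ lost its token at $y$ in round $t$. Different pairs $(t,c)$ give different slots. So there are at most $n<Rq/4$ such pairs $(t,c)$, and Lemma \ref{design} applies.

It follows that at each $y$ some set of at most $2k$ slots meets all the bad pairs. The set of points at which a given pair is bad is compact. So $W$ is covered by the open sets
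$$\{y\in W\mid I\text{ meets every pair that is bad at }y\},\qquad I\subset[n],\ |I|\leq2k\,.$$
By Lemma \ref{boundary}(b) they have open subsets $W_I$ that cover the targets of all $L_R$-tokens with owners in $A_R$ and satisfy $\sum W_I\prec W+V$. Let $T_*$ be the open set of points of $O_R$ that own an $L_R$-token with target in $W_I$ and slot in $I$, for some $I$. A token is determined by its target and slot, so $T_*\prec2k(W+V)$. Hence $T=T_0\cup\dots\cup T_R\cup T_*$ satisfies the required bound.

Any two $L_R$-tokens with owners in $A\setminus T$ and a common target are separated. Partition $A\setminus T$ into the compact sets on which $L_R$ is constant, and regard the labels as options leading into $W$. We check that these data are $S$-solvable.

Fix $x\in X$. There are at most $|S|$ clients at $x$. Suppose that two different options of clients occupy the same element, that is, $\gamma s=\gamma's'$. Then they give different tokens with a common target, so these tokens are separated in some round $t$. Record this conflict as an edge between the two clients, in a multigraph indexed by $t$ and the two slots. A cycle in this multigraph would give a short cycle on the rigid owners of round $t$. So by Lemma \ref{round}(a), each of these at most $Rn^2$ multigraphs is a forest.

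In each forest assign distinct endpoints to the edges, and for each edge discard the option at the assigned endpoint. No conflict remains, and each client keeps at least half of its $2Rn^2$ options. By Lemma \ref{average} we have $A\setminus T\prec_X4W$. The factor map is proper, so the same holds for some open neighbourhood $D$ of $A\setminus T$ in $Z$.
\end{proof}

\section{The proof of Theorem \ref{main}}
Minimality will be used only through cocompactness and the following property.
\begin{itemize}
\item[(D)] For every full open set $U$ and every $J\geq1$ there is a full open set $U'$ with $JU'\prec U$.
\end{itemize}

\begin{proposition}\label{final}
Suppose that $\Gamma\actson X$ is amenable and cocompact, satisfies (D), and has no non-zero invariant Radon measure. Then $A\prec U$ for every compact family $A$ and every full open set $U$.
\end{proposition}
\begin{proof}
By (D) it is enough to show that $A\prec CU$ with an absolute constant $C$. For $j\geq2$ put
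$$N_j=j^2,\qquad n_j=4N_j2^j,\qquad R_j=2^{j-2},\qquad q_j=65N_j,\qquad k_j=q_j^2\,.$$
Then $\sum1/N_j\leq1$ and $R_jq_j>4n_j$. Fix an absolute constant $j_0\geq2$ such that for $j>j_0$
$$R_j>16k_j\log n_j\qquad\text{and}\qquad R_j+1+8k_j\leq2^{j-1}\,.$$
Let $K^{(j)}$ be the number given by Proposition \ref{phase} for $n_j,q_j,R_j$. Put $M_{j_0}=1$ and $M_j=K^{(j)}M_{j-1}$.

Take the factor of Proposition \ref{factor}, with support family $V_0\prec_X9U$. By Lemma \ref{tarski} there is $J>j_0$ such that, in this factor, every multiple of the image of $A$ is $\prec2^JV_0$. By (D) there is $u\in C_c(X)$ such that $V_*=\{u\neq0\}$ is full and $JV_*\prec_XU$. Add $u$ to the generators. We get a factor $Z$ with support family $V=V_0+V_*\prec_X10U$. Pulling back to $Z$, we obtain a compact family $A_J\supset A$ with
\begin{equation}\label{induct}
M_jA_j\prec2^jV
\end{equation}
for $j=J$. Take the families $W_j$, $j_0<j\leq J$, from Lemma \ref{cells}.

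Suppose that $j>j_0$ and that a compact family $A_j$ satisfies \eqref{induct}. We regard $A_j$ as a single set. Since $K^{(j)}(M_{j-1}A_j)\prec n_jW_j$, Proposition \ref{phase} applies to $M_{j-1}A_j$. It covers the $c$-th copy of $A_j$ by open sets $T_c$ and $D_c$ such that
$$\sum_cT_c\prec(R_j+1+2k_j)V+2k_jW_j\prec2^{j-1}V,\qquad\sum_cD_c\prec_X4W_j\,.$$
Put $G_j=\bigcup_cD_c$ and $A_{j-1}=A_j\setminus G_j$. Then $G_j\prec_X4W_j$. The compact set $A_{j-1}$ lies in every $T_c$, so \eqref{induct} holds for $j-1$.

At the end, $A_{j_0}$ has an open neighbourhood that is $\prec2^{j_0}V$. This neighbourhood and the open sets $G_j$ cover $A_J$. Therefore, in $X$,
$$A\prec2^{j_0}V+4\sum_jW_j\prec2^{j_0}V+4JV_*+8V\prec(10\cdot2^{j_0}+84)\,U\,.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\lambda$ is a non-zero invariant Radon measure, then some open set $U$ has $0<\lambda(U)<\infty$, and $2U\prec U$ is impossible. So (i) and (ii) exclude each other.

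Suppose that (i) fails. By minimality every non-empty open set $U$ is full, and the action is cocompact. An orbit meets $U$ in infinitely many points, since otherwise its counting measure would be a Radon measure. Hence every point has a neighbourhood with $J$ disjoint translates in $U$, and (D) holds. Now Proposition \ref{final} gives (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cstar}]
The crossed product is separable, simple \cite{AS} and nuclear \cite{AD}, and it satisfies the UCT \cite{Tu}. In case (i) the measure induces a faithful densely defined lower semicontinuous trace, so the algebra is stably finite. In case (ii) we use Ma's theorem that a minimal, topologically principal, purely infinite, locally compact Hausdorff \'etale groupoid has a purely infinite reduced $C^*$-algebra \cite[Corollary 1.2]{Ma}.
\end{proof}

\section{A remark about non-minimal actions}
Proposition \ref{final} also applies beyond minimal actions. The hypothesis of the next theorem holds, for example, if there are only finitely many invariant open sets, or if $X$ is totally disconnected.

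\begin{theorem}\label{nonmin}
Let $\Gamma\actson X$ be an amenable action of a countable group on a locally compact Hausdorff space. Suppose that every invariant open set is a union of cocompact invariant open sets. Then the action is purely infinite if and only if no invariant open set carries a non-zero invariant Radon measure.
\end{theorem}
\begin{proof}
Such a measure rules out pure infiniteness, as before. Suppose that there is none. We first verify (D) for a cocompact invariant open set $I$. Let $U$ be full in $I$.

Every orbit in $I$ meets $U$ in infinitely many points. So every $x\in I$ has an open neighbourhood $O$ with $J$ disjoint translates in $U$. After intersecting $O$ with a cocompact invariant open set that contains $x$ and lies in $\Gamma O$, we may assume that $\Gamma O$ is cocompact. Finitely many such sets $I_t=\Gamma O_t$ cover $I$. Let $\gamma_{t,1}O_t,\dots,\gamma_{t,J}O_t\subset U$ be the disjoint translates.

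We choose recursively open sets $U_t$, with compact closures in $O_t$, such that all the sets $\gamma_{t,j}\overline{U_t}$ are disjoint and
$$\Gamma(U_1\cup\dots\cup U_t)=I_1\cup\dots\cup I_t\,.$$
At step $t$, remove from $O_t$ the points that some $\gamma_{t,j}$ sends into an earlier set $\gamma_{s,j'}\overline{U_s}$. What remains is open, and the removed points lie in $I_1\cup\dots\cup I_{t-1}$. Since $I_t$ is cocompact, a large enough relatively compact open subset of the remainder serves as $U_t$. The union $U'$ of the $U_t$ is full in $I$ and $JU'\prec U$. This proves (D).

Now let $U\subset X$ be open and let $K\subset U$ be compact. There is a cocompact invariant open set $I$ with $K\subset I\subset\Gamma U$. The set $U\cap I$ is full in $I$, so $2K\prec U\cap I$ by Proposition \ref{final}. Hence $2U\prec U$.
\end{proof}

We do not know whether the hypothesis on invariant open sets in Theorem \ref{nonmin} can be omitted.

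\end{document}
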